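\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\def\eps{\epsilon}
\def\D{\mathcal{D}}
\def\R{\mathbb{R}}
\def\W{\mathcal{W}}
\def\uu{\mathfrak{u}}
\def\Op{\mathrm{Op}}
\def\loc{\mathrm{loc}}
\def\rem{\mathrm{rem}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Klein--Gordon systems with different speeds in 2D]{Quasilinear Klein--Gordon systems with different speeds: global solutions in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Systems of Klein--Gordon equations with different speeds model the interaction of several families of dispersive waves. We prove global regularity and scattering for small solutions in two space dimensions, for pairwise distinct speeds and arbitrary quadratic quasilinear nonlinearities. The only other assumption on the system is that no three resonant waves share the same group velocity. This holds whenever the masses are equal, and for two equations it says that neither mass is twice the other.

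The space-time resonances may be degenerate and may feed one another, and the resonant energy increments need not gain derivatives. The proof combines an $L^2$ bound for operators localized to the time resonant set, a convolution estimate with one almost radial factor, and a smoothing estimate across moving fronts.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many media carry several families of waves, each with its own cutoff frequency and its own limiting speed. The longitudinal and transverse oscillations of a plasma are the standard example. The basic model for their interaction is a system of Klein--Gordon equations with different masses and speeds, coupled through quadratic terms.

When all the speeds agree, small solutions are well understood. Global regularity in 3D is due to Klainerman \cite{Kl} and Shatah \cite{Sh}. In 2D it was proved in \cite{ST,OTT} for scalar equations and in \cite{Su1,Ts} for systems with nonresonant masses; see \cite{DFX} for resonant masses under a null condition. Different speeds destroy Lorentz invariance and create space-time resonances. In 3D, Germain \cite{Ge} treated semilinear systems under a separation condition on these resonances, Ionescu--Pausader \cite{IP} treated quasilinear systems under explicit nondegeneracy conditions, and Deng \cite{De} removed those conditions.

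In 2D the resonances also spoil the borderline $1/t$ decay of the linear flow, as shown by Bernicot--Germain \cite{BG}. Deng--Ionescu--Pausader \cite{DIP} overcame this for one physical model, the Euler--Maxwell system for electrons. Their key idea is that a curvature property of the time resonant set gives an $L^2$ gain which substitutes for integrable decay; it was developed further for water waves in \cite{DIPP}. Zhu \cite{Zh} later treated semilinear multispeed systems in 2D under nondegeneracy conditions. To our knowledge the problem for general quasilinear systems has remained open.

In this paper we solve it when the speeds are distinct, under a single condition which extends the classical nonresonance of the masses.

\subsection{The system and the Main Theorem}

Let $b_j,c_j>0$ for $1\le j\le d$. We consider real solutions $u=(u_1,\dots,u_d)$ on $[0,\infty)\times\R^2$ of
\begin{equation}\label{KG}
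(\partial_t^2-c_j^2\Delta+b_j^2)u_j=\sum_{k=1}^d\sum_{\alpha=0}^2\sum_{\beta=1}^2G_{jk}^{\alpha\beta}(u,\partial u)\,\partial_\alpha\partial_\beta u_k+Q_j(u,\partial u).
\end{equation}
Here $\partial_0=\partial_t$ and $\partial u=(\partial_tu,\nabla u)$. The functions $G^{\alpha\beta}_{jk}$ and $Q_j$ are real and smooth near the origin, with $G(0)=0$, $Q(0)=0$, $Q'(0)=0$. We assume:
\begin{itemize}
\item[(H)] either the speeds $c_j$ are pairwise distinct, or $G_{jk}^{\alpha\beta}=\delta_{jk}G_j^{\alpha\beta}$ with $G_j^{\alpha\beta}=G_k^{\alpha\beta}$ whenever $c_j=c_k$.
\end{itemize}
The second alternative contains all semilinear systems.

Let $\mathcal P:=\{\pm1,\dots,\pm d\}$, $b_{-j}:=b_j$, $c_{-j}:=c_j$, and
\[
\Lambda_{\pm j}(\xi):=\pm\sqrt{b_j^2+c_j^2|\xi|^2},\qquad U_\sigma:=(\partial_t-i\Lambda_\sigma)u_{|\sigma|},\qquad V_\sigma:=e^{it\Lambda_\sigma}U_\sigma .
\]
Our condition on the masses and speeds is:
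\begin{itemize}
\item[(NR)] there are no $\sigma_1,\sigma_2,\sigma_3\in\mathcal P$ and $\xi_1,\xi_2,\xi_3\in\R^2$ such that
\[
\sum_i\xi_i=0,\qquad \sum_i\Lambda_{\sigma_i}(\xi_i)=0,\qquad \nabla\Lambda_{\sigma_1}(\xi_1)=\nabla\Lambda_{\sigma_2}(\xi_2)=\nabla\Lambda_{\sigma_3}(\xi_3).
\]
\end{itemize}
Write $U=(U_\sigma)_{\sigma\in\mathcal P}$, $V=(V_\sigma)_{\sigma\in\mathcal P}$, and $\Omega:=x_1\partial_2-x_2\partial_1$.

\begin{theorem}\label{main}
Assume {\rm(H)} and {\rm(NR)}. Let $N$ be a sufficiently large integer, depending on the masses and speeds, and let $\theta\in(0,1]$. There is $\overline\eps>0$ with the following property. If the initial data satisfy
\begin{equation}\label{data}
\|U(0)\|_{H^{N+1}}+\|\Omega U(0)\|_{H^1}+\|\jb{x}^\theta U(0)\|_{L^2}=\eps_0\le\overline\eps,
\end{equation}
then \eqref{KG} has a unique global solution with $U\in C([0,\infty);H^{N+1})$. Moreover, there is $V_\infty\in H^N$ such that, for all $t\ge0$,
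\begin{equation}\label{concl}
\|U(t)\|_{H^N}+\|\Omega U(t)\|_{L^2}+[\log(2+t)]^{100}\|V(t)-V_\infty\|_{L^2}\lesssim\eps_0 .
\end{equation}
In particular, the solution scatters in $H^s$ for every $s<N$.
\end{theorem}

\begin{remark}\rm
(i) Condition (NR) is explicit. Since $\nabla\Lambda_\sigma=c_\sigma^2\xi/\Lambda_\sigma$, it fails exactly when, for some $i,j,k$, either $b_i+b_j=b_k$, or there is $0<s<\min(c_i,c_j,c_k)$ with
\begin{equation}\label{explicit}
e_i+e_j=e_k,\qquad \frac{e_i}{c_i^2}+\frac{e_j}{c_j^2}=\frac{e_k}{c_k^2},\qquad e_l:=b_l(1-s^2/c_l^2)^{-1/2}.
\end{equation}
Unless $c_i=c_j=c_k$, these equations force $c_k$ to lie strictly between $c_i$ and $c_j$. So if there are at most two different speeds, (NR) is just the condition $b_i+b_j\ne b_k$. If the masses are equal then (NR) holds for all speeds, because $e_k>e_i,e_j$ gives $c_k<c_i,c_j$.

(ii) Some condition is needed: for equal speeds and resonant masses the energy can grow \cite{Su2}. We do not claim that (NR) is necessary in all cases. We also do not treat repeated speeds with a general matrix-valued principal part, and we have not optimized $N$ or the rate in \eqref{concl}.
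\end{remark}

\subsection{Challenges and main ingredients}

Two properties of the Euler--Maxwell system that are used in \cite{DIP} fail for \eqref{KG}.
\begin{itemize}
\item In \cite{DIP} each cubic term in the energy identity is either nonresonant or gains a derivative. In \eqref{KG} a fast wave of arbitrarily high frequency can resonate with a slower wave of bounded frequency, with no gain.
\item In \cite{DIP} the space-time resonances are nondegenerate and their outputs are separated from their inputs. Here neither need hold, so we cannot build the norms around a known singularity of the profile.
\end{itemize}

\subsubsection{Dispersive analysis}
For $t\approx T$ we split the solution into a localized free wave and a remainder, whose size is a large negative power of $\log T$. Interactions with the localized wave gain a power of $T$. This follows from the $L^2$ bound of \cite{DIP}, which we prove in the form we need in Lemma \ref{L2lem}. The curvature condition behind it is verified for all parameters satisfying (NR) in Proposition \ref{phase}.

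Interactions with the remainder lose only a power of $\log T$. This follows from Lemma \ref{LW}, a convolution estimate related to the nonlinear Loomis--Whitney inequalities of \cite{BCW,BHT}. It requires angular regularity of just one factor, and holds even at space-time resonances. The use of almost radial profiles follows \cite{De,DIP}. Both estimates are applied in a space in the spirit of \cite{Bo}.

\subsubsection{Energy estimates}
These estimates lose derivatives, so they do not cover a very high frequency wave of speed $c_\nu$ meeting a low frequency wave of speed $c_\mu$. The nonresonant part of that interaction is removed by a normal form \cite{Sh}. In the resonant part, the low frequency is nearly parallel to $x$ because that wave is almost radial. Resonance then forces the radial velocity of the high frequency wave to exceed $c_\mu$ in absolute value. The high frequency wave therefore crosses transversally every circle that encloses a fixed amount of the energy of the slow wave. We use these circles as fronts in a positive commutator argument. This adapts ideas behind Alinhac's ghost weight \cite{Al}, Doi's smoothing estimates \cite{Doi}, and bilinear virial identities \cite{PV}.

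\subsection{Organization of the paper}
Section \ref{S2} introduces the norms and the bootstrap proposition, and section \ref{S3} collects basic lemmas. The energy estimates occupy sections \ref{S4} and \ref{S5}. The bootstrap is closed in section \ref{S6}. Section \ref{S7}, which is independent of the rest, contains the estimates on phase functions.

\section{Function spaces and the main proposition}\label{S2}

\subsection{Notation and the $X$ norm}

Fix an even smooth $\varphi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $D=-i\nabla$, $P_{\le M}=\varphi(|D|/M)$, and $P_{>M}=1-P_{\le M}$. The letter $K$ ranges over $1,2,4,\dots$, with $P_1=P_{\le1}$ and $P_K=P_{\le K}-P_{\le K/2}$ otherwise. We write $\xi\times\eta=\xi_1\eta_2-\xi_2\eta_1$, and $S^r$ for the symbol class $S^r_{1,0}$.

We fix an absolute integer $N_0\ge10$, large enough for the finitely many uses of symbolic calculus below. Then we choose $\D$, $C_0$, $N_1$, $N$, and $1/\delta$ large, in this order. Constants $C$ and $c_\ast>0$ appearing in \emph{exponents} do not depend on $N_1,N,\delta$. Multiplicative constants may depend on all fixed parameters.

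Let $\Lambda=\mathrm{diag}(\Lambda_\sigma)$. Since $u_j=\frac i2\Lambda_j^{-1}(U_j-U_{-j})$ and $\partial_tu_j=\frac12(U_j+U_{-j})$, we have $Y:=(u,\partial u)=q(D)U$ with $q\in S^0$. The system becomes
\begin{equation}\label{sys}
\Big(\partial_t+i\Lambda+i\sum_lG_l(Y)A_l(D)\Big)U=Q(Y),
\end{equation}
where the $G_l$ list the coefficients in \eqref{KG} and the $A_l\in S^1$ are real matrices. We set
\[
\uu(t):=\|U(t)\|_{W^{N_1,\infty}},\qquad W^j:=\jb{D}^j\big(\jb{D}^NU,\ \Omega U\big),\quad j\in\{0,1\}.
\]

Below $m\ge1$ is an integer, $T=2^m$, and $I=[T,T']$ with $T'\le2T$. Space-time norms are taken over $I$ unless stated otherwise.

\begin{definition}
Let $\phi(t)=e^{-it\Lambda_\sigma}f(t)$ for $t\in\R$, with $f(t)=\int e^{it\tau}f_\tau\,d\tau$. We define
\[
\|\phi\|_{X_\sigma}:=\int_\R\|f_\tau\|_{L^2}\,d\tau+\|\partial_tf\|_{L^2(\R\times\R^2)} .
\]
If $\phi$ is only given on $I$, we first extend $f$ by its endpoint values and multiply it by $\varphi(t/2T)$. For forcing terms we use
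\[
\|F\|_{X'_\sigma}:=\|F\|_{L^2L^2}+\sup\Big\{\Big|\int_J\jb{F,h}\,dt\Big|:\ J\subseteq I\text{ an interval},\ \|h\|_{X_\sigma}\le1\Big\},
\]
where $h$ is defined on $\R$. Finally,
\[
[f]:=\|f\|_{L^2}^{1/2}\big(\|f\|_{L^2}+\|\Omega f\|_{L^2}\big)^{1/2},\qquad [\phi]_X:=\|\phi\|_X^{1/2}\big(\|\phi\|_X+\|\Omega\phi\|_X\big)^{1/2}.
\]
\end{definition}

Each component of a vector is measured in the norm with its own index $\sigma$, which we usually omit. A free wave $e^{-it\Lambda}f$ on $I$ has $X$ norm $\approx\|f\|_{L^2}$. Also $\|\phi\|_{L^\infty L^2}\le\|\phi\|_X$ and $\int[f_\tau]\,d\tau\le[\phi]_X$.

\subsection{The main bootstrap proposition}

\begin{proposition}\label{boot}
Let $U$ be a solution of \eqref{sys} on $[0,T^\ast]$, $T^\ast\ge2$, which is Schwartz in $x$ and satisfies \eqref{data}. Let $\eps_1=\eps_0^{2/3}$. Assume that
\begin{equation}\label{B1}
\|W^0(t)\|_{L^2}+\jb{t}^{-1}\|\jb{x}^\theta U(t)\|_{L^2}\le\eps_1\qquad\text{for }t\in[0,T^\ast],
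\end{equation}
and that on each nonempty interval $I=[2^m,2^{m+1}]\cap[0,T^\ast]$, $m\ge1$,
\begin{equation}\label{B2}
m^{-1}\|\jb{D}^{-2}W^0\|_X+m^{101}\|U-e^{-it\Lambda}V(2^m)\|_X\le\eps_1 .
\end{equation}
If $\overline\eps$ is small enough, then \eqref{B1} and \eqref{B2} hold with $C\eps_0$ in place of $\eps_1$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Under (H), the first order system for $Y$ is symmetrizable hyperbolic near $Y=0$. It is therefore locally well posed, regularity and spatial decay persist, and the solution continues as long as its $H^N$ norm is small; see \cite[Chapter 7]{Me}. On $[0,2]$ the usual energy estimates bound the norms in \eqref{data} by $C\eps_0$.

For Schwartz data, Proposition \ref{boot} and a continuity argument give a global solution satisfying \eqref{B1}--\eqref{B2} with $C\eps_0$. Summing \eqref{B2} over $m$ gives \eqref{concl}. General data are approximated in the norm \eqref{data} using radial cutoffs and mollifiers. The bounds pass to the limit by compactness and uniqueness.
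\end{proof}

In sections \ref{S3}--\ref{S6} we work under the hypotheses of Proposition \ref{boot}.

\section{Main lemmas}\label{S3}

\subsection{Operator estimates}

We denote by $a(x,D)$ and $\Op(a)$ the standard and Weyl quantizations. We use the basic calculus of the classes $S^r$, with bounds depending on $N_0$ derivatives of the symbols. Recall that $\Op(a)$ is symmetric when $a$ is real. A weight $w>0$ on $\R^2$ is \emph{temperate} if $w(x)\lesssim\jb{x-y}^2w(y)$.

\begin{lemma}\label{CV}
Let $w,w'$ be temperate, and let $\alpha$ range over $|\alpha|\le N_0$.

{\rm(i)} If $|\partial^\alpha a(x,\zeta)|\le w(x)$, then $\|w'a(x,D)f\|_{L^2}\lesssim\|ww'f\|_{L^2}$.

{\rm(ii)} If $|\partial^\alpha\nabla_\zeta a|\le1$ and $|\partial^\alpha\nabla\psi(x)|\le w(x)$, then $\|w'[\Op(a),\psi]f\|_{L^2}\lesssim\|ww'f\|_{L^2}$.
\end{lemma}

\begin{proof}
After mollification we may assume that the derivatives of each weight are bounded by a multiple of the weight. Up to a constant, the commutator in (ii) has amplitude $\nabla_\zeta a(\frac{x+y}2,\zeta)\cdot\int_0^1\nabla\psi(y+s(x-y))\,ds$. In both cases, multiplying the amplitude by $w'(x)/(ww')(y)$ gives one whose derivatives are $O(\jb{x-y}^4)$. Integration by parts in $\zeta$ removes this growth, and the Calder\'on--Vaillancourt theorem \cite{CV} applies.
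\end{proof}

For a smooth symbol $B$ we define
\[
B[\phi,f](x):=\iint e^{ix\cdot(\xi+\zeta)}B(\xi,\zeta)\widehat\phi(\xi)\widehat f(\zeta)\,d\xi d\zeta .
\]
We call $B$ \emph{admissible} if
\[
\|B\|:=\max_{|\alpha|,|\beta|\le N_0}\ \sup_{\xi,\zeta}\ \jb{\xi}^{-5-|\beta|}\jb{\zeta}^{|\beta|}|\partial_\xi^\alpha\partial_\zeta^\beta B|<\infty .
\]
If $\widehat\phi$ is supported in $|\xi|\le2K$, integration by parts in $\xi$ shows that $B[\phi,f]=a(x,D)f$, where
\begin{equation}\label{symb}
|\partial_x^\alpha\partial_\zeta^\beta a(x,\zeta)|\lesssim\|B\|K^C\jb{\zeta}^{-|\beta|}\int\jb{x-y}^{-10}|\phi(y)|\,dy,\qquad|\alpha|,|\beta|\le N_0 .
\end{equation}
Summing over $K$ gives, for general $\phi$,
\begin{equation}\label{Bbd}
\|B[\phi,f]\|_{L^2}\lesssim\|B\|\,\|\phi\|_{W^{N_1,\infty}}\|f\|_{L^2}.
\end{equation}
An admissible symbol is \emph{low-high} if it is supported in $|\zeta|\ge\D^5\jb{\xi}^4/4$. Borrowing a term from \cite{DIP}, it is \emph{strongly semilinear} if it is supported in $|\zeta|\le\D^5\jb{\xi}^4$. The cutoff
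\[
\chi(\xi,\zeta):=\varphi\big(\D^5\jb{\xi}^4/\jb{\zeta}\big)
\]
splits every admissible symbol into one of each type.

\subsection{Linear estimates}

Recall the dispersive bound
\begin{equation}\label{disp}
\|e^{-it\Lambda_\sigma}P_{\le M}f\|_{L^\infty}\lesssim M^C\jb{t}^{-1}\|f\|_{L^1},\qquad M\ge1 .
\end{equation}

\begin{lemma}\label{lin}
{\rm(i)} If $\phi$ has frequencies $|\xi|\le M$, then
\[
\|\phi\|_{L^4(\R\times\R^2)}+m^{-1/2}\|\phi\|_{L^2L^\infty}\lesssim M^C\|\phi\|_X .
\]
{\rm(ii)} If $(\partial_t+i\Lambda)\phi=F$ on $I$, then $\|\phi\|_X\lesssim\|\phi(T)\|_{L^2}+m\|F\|_{X'}$.
\end{lemma}

\begin{proof}
For free waves, (i) follows from \eqref{disp} by the usual $TT^\ast$ argument. The factor $m^{1/2}$ comes from $\int_0^T\jb{t}^{-1}dt$. The general case follows by integration in $\tau$.

In (ii) we may assume $\phi(T)=0$ and $\|F\|_{X'}=1$. Let $f$ be the extended profile and $F^0=\mathbf 1_Ie^{it\Lambda}F$. Testing against free waves gives $\|f(t)\|_{L^2}\lesssim1$. Hence $\|f_\tau\|_{L^2}\lesssim T$, $\|\partial_tf\|_{L^2(\R\times\R^2)}\lesssim1$, and
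\[
|\tau|\,\|f_\tau\|_{L^2}\lesssim\|F^0_\tau\|_{L^2}+\jb{T\tau}^{-1}.
\]
The first two bounds control the ranges $|\tau|\le1/T$ and $|\tau|\ge1$. For the rest, test $F$ against
\[
h=e^{-it\Lambda}\int_{1/T\le|\tau|\le1}e^{it\tau}\frac{F^0_\tau}{\|F^0_\tau\|_{L^2}}\frac{d\tau}{|\tau|},
\]
which satisfies $\|h\|_X\lesssim m$.
\end{proof}

\subsection{Decomposition of the solution}

\begin{lemma}\label{dec}
Let $R=T^{\delta^2}$. On $I$ we can write $U=U^\loc+U^\rem$, where $U^\loc=e^{-it\Lambda}V^\loc$ is a free wave with frequencies $|\xi|\le2R$, and
\begin{gather}
\|\jb{x}^5V^\loc\|_{L^1}\lesssim\eps_1R^6,\qquad[P_KV^\loc]\lesssim\eps_1K^{-N/2},\label{loc}\\
m^{80}\|P_KU^\rem\|_X+m^{40}[P_KU^\rem]_X\lesssim\eps_1K^{-N/30},\label{rem}\\
\|U^\loc\|_{L^\infty W^{N_1,\infty}}\lesssim\eps_1T^{-1+\delta/2},\qquad\|U^\rem\|_{(L^2\cap L^\infty)W^{N_1,\infty}}+\|\uu\|_{L^2\cap L^\infty}\lesssim\eps_1m^{-70}.\label{inf}
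\end{gather}
\end{lemma}

\begin{proof}
Let $t_0=2^{\lceil\theta\delta^2m/10\rceil}\le T$ and $V^\loc:=P_{\le R}[\varphi(|x|/R)V(t_0)]$. The cutoffs commute with $\Omega$, so $\|V^\loc\|_{H^N}+\|\Omega V^\loc\|_{L^2}\lesssim\eps_1$, and \eqref{loc} follows.

Since $\nabla\Lambda$ is bounded, \eqref{B1} gives $\|\jb{x}^\theta V(t_0)\|_{L^2}\lesssim\eps_1t_0^2$. Hence $\|V(t_0)-V^\loc\|_{L^2}\lesssim\eps_1R^{-\theta/2}$. Summing \eqref{B2} gives $\|V(T)-V(t_0)\|_{L^2}\lesssim\eps_1m^{-100}$. Using \eqref{B2} again,
\[
\|P_KU^\rem\|_X\lesssim\eps_1\min(m^{-100},mK^{2-N}),\qquad\|\Omega P_KU^\rem\|_X\lesssim\eps_1mK^2 .
\]
The minimum is at most $m^{-89}K^{-(N-2)/10}$, which gives \eqref{rem}. Finally, \eqref{inf} follows from \eqref{disp}, Lemma \ref{lin} (i), and Bernstein's inequality.
\end{proof}

\section{Energy estimates, I: the quasilinear terms}\label{S4}

Let $W$ consist of one or two $\mathbb C^{\mathcal P}$-valued blocks, smooth in $t$ and Schwartz in $x$. We say that $W$ solves a \emph{linearized equation with source $F$} if
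\begin{equation}\label{Lin}
\Big(\partial_t+i\Lambda+i\sum_lG_l(Y)A_l(D)\Big)W=B[U,W]+\mathcal C+F,\qquad\|\mathcal C(t)\|_{L^2}\lesssim\uu(t)^2\|W(t)\|_{L^2}.
\end{equation}
The operator on the left acts on each block. Each component of $B[U,W]$ is a finite sum of fixed admissible operators, applied to a component of $U$ and a component of $W$. Terms obeying the bound on $\mathcal C$ are called \emph{cubic}.

\begin{proposition}\label{EE}
If $W$ solves \eqref{Lin} on $I$, then
\begin{equation}\label{E1}
\|W\|_{L^\infty L^2}\le(1+C\eps_1)\|W(T)\|_{L^2}+C\|F\|_{(L^1\cap L^2)L^2}.
\end{equation}
If $F=0$, then in addition
\begin{gather}
\|\jb{D}^{-2}W\|_X\lesssim m\|W(T)\|_{L^2},\label{E2}\\
\|W\|_{L^\infty L^2}\le(1+Cm^{-2})\|W(T)\|_{L^2}+CT^{-\delta/2}\|W\|_{L^\infty H^1}.\label{E3}
\end{gather}
\end{proposition}

\subsection{Quasilinear variables}

Write $\sigma\sim\nu$ if $\sigma$ and $\nu$ have the same sign and $c_\sigma=c_\nu$. Let $\mathcal A(Y,\zeta)=\Lambda(\zeta)+\sum_lG_l(Y)A_l(\zeta)$. Its homogeneous principal part is a real matrix, equal to $\mathrm{diag}(\pm c_j|\zeta|)$ at $Y=0$.

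If the speeds are distinct, the eigenvalues of this matrix stay simple, hence real, for small $Y$. In the second case of (H) the same is true of each of its $2\times2$ blocks, and blocks with equal speeds coincide. We diagonalize and cut off near $\zeta=0$. This gives a matrix $s(Y,\zeta)\in S^0$ and a real diagonal matrix $g(Y,\zeta)\in S^1$, smooth in $Y$ and vanishing at $Y=0$, such that
\begin{equation}\label{diag}
(\Lambda+g)(1+s)-(1+s)\mathcal A\in S^0,\qquad g_\sigma=g_\nu\ \text{ if }\sigma\sim\nu .
\end{equation}
We evaluate these symbols at $Y(t,x)$ and define
\[
T_g:=\Op\big(\chi(D_x,\zeta)g\big),\qquad L:=\partial_t+i\Lambda+iT_g,\qquad\W:=W+\Op(s)W .
\]
The symbol of $T_g$ is real and has $S^1$ seminorms $\lesssim\uu$. Also $\|\W-W\|_{H^j}\lesssim\uu\|W\|_{H^j}$ for $j=0,1$.

\begin{lemma}\label{diaglem}
If $W$ solves \eqref{Lin}, then
\begin{equation}\label{Weq}
L\W=B^{lh}[U,\W]+B^{ss}[U,\W]+\mathcal C'+F',
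\end{equation}
where $B^{lh}$ is low-high, $B^{ss}$ is strongly semilinear, $\mathcal C'$ is cubic, and $\|F'\|_{L^2}\lesssim\|F\|_{L^2}$.
\end{lemma}

\begin{proof}
We have
\[
L\W=\big(\Op(\partial_ts)+i\mathcal E\big)W+i(T_g-\Op(g))\W+(1+\Op(s))\big(B[U,W]+\mathcal C+F\big),
\]
where $\mathcal E=(\Lambda+\Op(g))(1+\Op(s))-(1+\Op(s))\mathcal A(Y,D)$. Split $s,g,G_l$ into their parts linear in $Y$ and remainders, and use \eqref{sys} for $\partial_tY$.

The cancellation \eqref{diag} holds separately for the linear and the higher order terms. By symbolic calculus, the higher order terms of $\mathcal E$ have $L^2$ operator norm $\lesssim\uu^2$. The same is true for those of $\Op(\partial_ts)$. It is also true for those of $T_g-\Op(g)$, since $\jb{\zeta}\lesssim\jb{\xi}^4$ on the support of $1-\chi$.

For $p\in S^r$, the operator $\Op(Y_k(x)p(\zeta))$ is bilinear, with symbol a multiple of $p(\zeta+\xi/2)$. By Taylor's formula in $\xi$, \eqref{diag}, and the support of $1-\chi$, all linear terms therefore have admissible symbols. By \eqref{Bbd}, replacing $W$ by $\W$ in them produces cubic errors. Finally, we split the symbols with $\chi$.
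\end{proof}

\subsection{Proof of Proposition \ref{EE}}

For $\omega\in\mathbb S^1$ and $0<\eta\le\D^{-4}$, let $\Pi_{\omega,\eta}$ be the multiplier with symbol
\[
\varphi\big(\eta^{-1}\big|\zeta/|\zeta|-\omega\big|\big)\big(1-\varphi(\eta|\zeta|)\big).
\]
On its support $\nabla\Lambda_\sigma=v+O(\eta)$, where $v:=\mathrm{sgn}(\sigma)c_\sigma\omega$. Fix an even mollifier $\varphi_0\ge0$ supported in the unit ball. A \emph{front} for $(\sigma,\omega,\eta)$ is a function $\ell(t,x)=(\varphi_0\ast\rho)(x)-r(t)$, with $\rho$ and $r$ Lipschitz, such that
\[
|\nabla\rho|\le1,\qquad|r'|\le\max_jc_j,\qquad(\partial_t+v\cdot\nabla)\ell\ge\eta^{1/2}.
\]
For $f\in H^1(I;L^2)\cap C(I;H^1)$, and with $L_\sigma$ the diagonal entries of $L$, we define
\begin{align*}
\|f\|_{E_\sigma}&:=\|f\|_{L^\infty L^2}+\|L_\sigma f\|_{L^2L^2},\\
\|f\|_{\mathcal S_\sigma}&:=\|f\|_{E_\sigma}+\sup_{\omega,\eta,\ell}\eta^{C_0}\|\jb{\ell}^{-1}\Pi_{\omega,\eta}f\|_{L^2L^2},\\
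\|f\|_{\mathcal T_\sigma}&:=\|f\|_{E_\sigma}+m^{-1/2}\|\jb{x}^{-1/2}P_{>2\D^4}f\|_{L^2L^2}.
\end{align*}
The norm $\mathcal T'_\sigma$ is defined like $X'_\sigma$, with $\mathcal T_\sigma$ in place of $X_\sigma$. Both are controlled by the norm of $(L^1\cap L^2)L^2$.

The functions $\mathrm{sgn}(\sigma)x\cdot\omega-r$, with $r\in\R$ constant, are fronts. Moreover
\[
\jb{x}^{-1}\lesssim T^{-1}+\int_{|r|\le T}\jb{r}^{-1}\jb{x\cdot\omega-r}^{-2}\,dr .
\]
Hence, using a finite angular partition and Lemma \ref{CV} for the second bound,
\begin{equation}\label{LE}
\|\jb{x}^{-1/2}\Pi_{\omega,\eta}f\|_{L^2L^2}\lesssim m^{1/2}\eta^{-C_0}\|f\|_{\mathcal S},\qquad\|f\|_{\mathcal T}\lesssim\|f\|_{\mathcal S}.
\end{equation}

The proposition rests on three lemmas, valid for all $\sigma,\mu,\nu\in\mathcal P$.

\begin{lemma}\label{LH}
If $B$ is low-high, then
\[
\|B[U^\loc_\mu,f]\|_{\mathcal T'_\sigma}+m^{20}\|B[U^\rem_\mu,f]\|_{\mathcal T'_\sigma}\lesssim\eps_1\|B\|\,\|f\|_{\mathcal S_\nu}.
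\]
\end{lemma}

\begin{lemma}\label{Mor}
We have $\|f\|_{\mathcal S}\lesssim\|f(T)\|_{L^2}+\|Lf\|_{\mathcal T'}$ and $\|f\|_{\mathcal S}\lesssim\|\jb{D}f\|_X$.
\end{lemma}

\begin{lemma}\label{SS}
If $B$ is strongly semilinear, then
\[
\|\jb{D}^2B[U_\mu,f]\|_{X'_\sigma}\lesssim\eps_1m^{-20}\|B\|\,\|\jb{D}^{-2}f\|_{X_\nu}.
\]
\end{lemma}

We assume them for now. The part of $T_g$ that is linear in $U$ becomes low-high after composition with $\jb{D}^{-1}$ on either side, and the rest becomes cubic. So Lemmas \ref{LH} and \ref{Mor}, with \eqref{inf} and \eqref{LE}, give
\begin{equation}\label{cons}
\|T_g\jb{D}^{-1}f\|_{\mathcal T'}+\|\jb{D}^{-1}T_gf\|_{\mathcal T'}\lesssim\eps_1\|f\|_{\mathcal S},\qquad\|\jb{D}^{-1}H\|_{X'}\lesssim\|H\|_{\mathcal T'} .
\end{equation}
Let
\[
\mathcal M:=\|\W\|_{\mathcal S}+m^{-1}\|\jb{D}^{-2}\W\|_X<\infty,\qquad\mathcal F:=\|F\|_{(L^1\cap L^2)L^2}.
\]
We first remove the strongly semilinear term. Let $(\partial_t+i\Lambda)Z=B^{ss}[U,\W]$ with $Z(T)=0$. Lemmas \ref{lin}, \ref{Mor}, and \ref{SS} give
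\begin{equation}\label{Zbd}
\|Z\|_{\mathcal S}+\|\jb{D}Z\|_{\mathcal S}\lesssim\|\jb{D}^2Z\|_X\lesssim\eps_1m^{-18}\mathcal M .
\end{equation}
The function $f=\W-Z$ solves
\[
Lf=B^{lh}[U^\loc,\W]+\mathcal R,\qquad\mathcal R:=B^{lh}[U^\rem,\W]-iT_gZ+\mathcal C'+F' .
\]
By Lemma \ref{LH}, \eqref{inf}, \eqref{cons}, and \eqref{Zbd},
\begin{equation}\label{Rbd}
\|B^{lh}[U^\loc,\W]\|_{\mathcal T'}\lesssim\eps_1\mathcal M,\qquad\|\mathcal R\|_{\mathcal T'}\lesssim\eps_1m^{-18}\mathcal M+\mathcal F .
\end{equation}
The same bounds, applied to \eqref{Weq}, give $\|\jb{D}^{-2}(\partial_t+i\Lambda)\W\|_{X'}\lesssim\eps_1\mathcal M+\mathcal F$. Lemmas \ref{Mor} and \ref{lin} now show that $\mathcal M\lesssim\|W(T)\|_{L^2}+\eps_1\mathcal M+\mathcal F$. Therefore
\[
\mathcal M\lesssim\|W(T)\|_{L^2}+\mathcal F .
\]
Since $\|f\|_{\mathcal T}\lesssim\mathcal M$, the bound \eqref{E1} follows from \eqref{Zbd}, \eqref{Rbd}, and the identity
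\begin{equation}\label{enid}
\|f(t)\|_{L^2}^2=\|f(T)\|_{L^2}^2+2\Re\int_T^t\jb{Lf,f}\,dt' .
\end{equation}

Now let $F=0$. By \eqref{Lin}, $\jb{D}^{-1}(\partial_t+i\Lambda)W$ is an admissible term $B'[U,\W]$ plus a cubic term. As above, $\|\jb{D}^{-2}(\partial_t+i\Lambda)W\|_{X'}\lesssim\eps_1\mathcal M$, which gives \eqref{E2}.

For \eqref{E3}, note that $\|f-W\|_{L^\infty L^2}\lesssim m^{-18}\mathcal M$. So we only need a better bound on the contribution of $B^{lh}[U^\loc,\W]$ to \eqref{enid}. By \eqref{Bbd} and \eqref{inf}, the part $P_{>T^\delta}\W$ contributes $\lesssim T^{-\delta/2}\|W\|_{L^\infty H^1}\mathcal M$. For $P_{\le T^\delta}\W$ we may replace $f$ by $P_{\le4T^\delta}f$. Both functions have $X$ norm $\lesssim mT^{2\delta}\mathcal M$. Lemma \ref{bil} (ii) below and \eqref{loc} then bound this contribution by $T^{C\delta-c_\ast}\mathcal M^2\lesssim m^{-2}\mathcal M^2$. This proves \eqref{E3}.\qed

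\subsection{Proof of Lemma \ref{LH}}

Assume $\|B\|=\|f\|_{\mathcal S_\nu}=1$, and let $\|h\|_{\mathcal T_\sigma}\le1$. The $L^2L^2$ part of the norm is controlled by \eqref{Bbd} and \eqref{inf}.

Fix $K$, and let $\phi$ be $P_KU_\mu^\loc$ or $P_KU_\mu^\rem$. Set $\eta=(\D K)^{-4}$. At the cost of a factor $K^C$, we may assume that $B$ is supported where $K/4\le\jb{\xi}\le4K$ and $|\zeta/|\zeta|-\omega|\le\eta$, for some $\omega$. Then $B[\phi,f]=B[\phi,\Pi f]$ with $\Pi=\Pi_{\omega,\eta}$. Let $v=\mathrm{sgn}(\nu)c_\nu\omega$, and split $B=(1-n)B+nB$, where
\[
n(\xi):=\varphi\big(\D K(v\cdot\xi-\Lambda_\mu(\xi))\big)\ \text{ if }\sigma\sim\nu,\qquad n:=0\ \text{ otherwise}.
\]

{\bf The nonresonant part.} Let $\Psi=\Lambda_\sigma(\xi+\zeta)-\Lambda_\nu(\zeta)-\Lambda_\mu(\xi)$. If $\sigma\not\sim\nu$, then $|\Psi|\gtrsim|\zeta|$ on the support of $B$. If $\sigma\sim\nu$, then
\[
\Psi=v\cdot\xi-\Lambda_\mu(\xi)+O(K\eta+K^2/|\zeta|),\qquad|\partial_\xi^\alpha\partial_\zeta^\beta\Psi|\lesssim K|\zeta|^{-|\beta|},
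\]
so $|\Psi|\ge(2\D K)^{-1}$ on the support of $(1-n)B$.

Let $\widetilde B=(1-n)B/(i\Psi)$ and $\mathcal N=\widetilde B[\phi,\cdot]$. As in \eqref{symb}, $\mathcal N$ has seminorms $\lesssim K^C\|\phi\|_{L^\infty}$, in $S^0$ if $\sigma\sim\nu$ and in $S^{-1}$ otherwise. In the first case $g_\sigma=g_\nu$. Thus in both cases
\[
\|T_{g_\sigma}\mathcal N-\mathcal NT_{g_\nu}\|_{L^2\to L^2}\lesssim K^C\uu\|\phi\|_{L^\infty}.
\]
We pair the identity
\[
((1-n)B)[\phi,f]=L_\sigma\mathcal Nf-\mathcal NL_\nu f-i(T_{g_\sigma}\mathcal N-\mathcal NT_{g_\nu})f-\widetilde B[(\partial_t+i\Lambda_\mu)\phi,f]
\]
with $h$ over $J$, and move $L_\sigma$ onto $h$. The result is bounded by
\[
K^C\big(\|\phi\|_{(L^2\cap L^\infty)L^\infty}+\|(\partial_t+i\Lambda_\mu)\phi\|_{L^1L^\infty}\big).
\]
The last term vanishes for $U^\loc$. For $U^\rem$ it is $\lesssim K^{2-N_1}\|\uu\|_{L^2}^2$, by \eqref{sys}. By \eqref{inf}, the sum over $K$ is $\lesssim\eps_1m^{-70}$.

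{\bf The resonant part, for a free wave.} Let $\phi=e^{-it\Lambda_\mu}\phi_0$ have frequencies $|\xi|\le2K$. Set $\psi=n(D)\phi$, and assume $\psi\ne0$. Then $(nB)[\phi,f]=B[\psi,\Pi f]$ and $[\psi(0)]\lesssim K^C[\phi_0]$. Since $|\Lambda_\mu(\xi)|-c_\mu|\xi|\gtrsim1/K$ and $\D$ is large,
\begin{equation}\label{Cher}
|v\cdot\xi|\ge(c_\mu+2\eta^{1/2})|\xi|\quad\text{and}\quad|\xi|\gtrsim1\qquad\text{on }\mathrm{supp}\,\widehat\psi .
\end{equation}
We bound $\psi$ separately outside and inside $\Sigma:=\{x:|v\cdot x|\ge(c_\mu+\eta^{1/2})|x|\}$.

If $x\notin\Sigma$, then $|x\times\xi|\gtrsim\eta^{1/2}|x|$ on $\mathrm{supp}\,\widehat\psi$. For this fixed $x$, we can therefore recover $\psi$ from $x\times\nabla\psi$ by convolution with a kernel bounded by $K^C|x|^{-1}\jb{\cdot}^{-10}$. Since $x\times\nabla\psi(y)=\Omega\psi(y)+(x-y)\times\nabla\psi(y)$, we get $|x||\psi(x)|\lesssim K^C(\|\psi\|_{L^\infty}+\|\Omega\psi\|_{L^\infty})$. Hence
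\begin{equation}\label{out}
\jb{x}^{1/2}|\psi(t,x)|\lesssim z(t):=K^C\|\psi\|_{L^\infty}^{1/2}\big(\|\psi\|_{L^\infty}+\|\Omega\psi\|_{L^\infty}\big)^{1/2},\qquad x\notin\Sigma .
\end{equation}
By Lemma \ref{lin} (i), $\|z\|_{L^2}\lesssim K^Cm^{1/2}[\phi_0]$.

To treat $\Sigma$, let $e[\psi]=|\partial_t\psi|^2+c_\mu^2|\nabla\psi|^2+b_\mu^2|\psi|^2$, let $\lambda=1+\|\Omega\psi\|_{L^2}/\|\psi\|_{L^2}$, and set
\[
e:=\sum_{|\alpha|\le2}\big(\lambda e[\partial_x^\alpha\psi]+\lambda^{-1}e[\partial_x^\alpha\Omega\psi]\big),\qquad e_0:=\int e\,dx\lesssim K^C[\phi_0]^2 .
\]
For $0<p<e_0$, let $r_p(t)$ be the least $r$ such that $\int_{|y|\le r}e(t,y)\,dy\ge p$. The local energy inequality gives $\int_{|y|\le r+c_\mu|t-t'|}e(t')\ge\int_{|y|\le r}e(t)$. Hence $r_p$ is Lipschitz with constant $c_\mu$. By Sobolev's inequality in polar coordinates, or on a ball if $|x|\le2$,
\[
\jb{x}|\psi(t,x)|^2\lesssim\int\jb{|x|-|y|}^{-2}e(t,y)\,dy=\int_0^{e_0}\jb{|x|-r_p(t)}^{-2}\,dp .
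\]
Define
\[
\rho(x):=\max\{x\cdot y:\ |y|\le1,\ v\cdot y\ge c_\mu+\eta^{1/2}\}.
\]
The convex set in this definition is nonempty by \eqref{Cher}, and it contains $\nabla\rho$ almost everywhere. Therefore
\[
\ell_p^\pm(t,x):=\pm\big((\varphi_0\ast\rho)(\pm x)-r_p(t)\big)
\]
are fronts for $(\nu,\omega,\eta)$. If $x\in\Sigma$, then $\rho(x)$ or $\rho(-x)$ equals $|x|$. Thus
\begin{equation}\label{in}
\jb{x}^{1/2}|\psi|\lesssim w:=\Big(\sum_\pm\int_0^{e_0}\jb{\ell_p^\pm}^{-2}dp\Big)^{1/2}\ \text{ on }\Sigma,\qquad\|w\Pi f\|_{L^2L^2}\lesssim K^C[\phi_0].
\end{equation}
The second bound follows from the definition of $\mathcal S_\nu$. The weight $\jb{x}^{-1/2}(w+z)$ is temperate and dominates $|\psi|$. So \eqref{symb} and Lemma \ref{CV} (i) give
\begin{equation}\label{resfree}
\|\jb{x}^{1/2}(nB)[\phi,f]\|_{L^2L^2}\lesssim K^Cm^{1/2}[\phi_0].
\end{equation}

{\bf Contribution of $U^\rem$.} We integrate \eqref{resfree} in $\tau$. The output has frequencies larger than $4\D^4$, so we may replace $h$ by $P_{>2\D^4}h$. The pairing is then $\lesssim K^Cm[P_KU^\rem]_X$. By \eqref{rem}, the sum over $K$ is $\lesssim\eps_1m^{-39}$.

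{\bf Contribution of $U^\loc$.} Here no power of $m$ may be lost. We have $K\lesssim R$, and $z\lesssim\eps_1R^C/T$ by \eqref{disp} and \eqref{loc}. By \eqref{Cher}, $|\nabla\Lambda_\mu|\gtrsim1$ on $\mathrm{supp}\,\widehat\psi$. Two integrations by parts give $|\psi|\lesssim\eps_1R^CT^{-2}$ when $|x|/T$ is small. Combining this with \eqref{out} and \eqref{in},
\[
|\psi|\lesssim T^{-1/2}w+\eps_1R^CT^{-3/2}\qquad\text{on }I\times\R^2 .
\]
Lemma \ref{CV} (i) now gives $\|(nB)[\phi,f]\|_{L^1L^2}\lesssim K^C[P_KV^\loc]+\eps_1R^CT^{-1/2}$. By \eqref{loc}, the sum over $K$ is $\lesssim\eps_1$.\qed

\subsection{Proof of Lemma \ref{Mor}}

Fix $\sigma,\omega,\eta$ and a front $\ell$. Let $\Pi=\Pi_{\omega,\eta}$, $\psi=\arctan\ell$, $h=\psi\Pi f$, and $\mathcal K=\|f\|_{\mathcal S}$. Then
\begin{equation}\label{morid}
\frac d{dt}\jb{\psi\Pi f,\Pi f}=\jb{[L,\psi]\Pi f,\Pi f}+2\Re\jb{Lf,\Pi h}+2\Re\jb{i[T_g,\Pi]f,h}.
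\end{equation}

In the first term on the right we may replace $\Lambda_\sigma$ by $v\cdot\zeta+\Lambda^\flat$. Here $\Lambda^\flat$ is $\Lambda_\sigma-v\cdot\zeta$, multiplied by a slightly wider cutoff that equals $1$ on the support of $\Pi$. On this wider sector $|\zeta|\gtrsim1/\eta$ and $|\Lambda_\sigma-v\cdot\zeta|\lesssim\eta^2|\zeta|$. It follows that $|\partial^\alpha\nabla\Lambda^\flat|\lesssim\eta$. Since $|\partial_x^\alpha\nabla\psi|\lesssim\jb{\ell}^{-2}$, Lemma \ref{CV} (ii) gives
\[
\jb{[L,\psi]\Pi f,\Pi f}\ge(\eta^{1/2}-C\eta)\|\jb{\ell}^{-1}\Pi f\|_{L^2}^2-C'\uu\|\jb{\ell}^{-1}\Pi f\|_{L^2}\|f\|_{L^2}.
\]
The constant $C$ is independent of $\D$, so $C\eta\le\eta^{1/2}/2$. The same lemma gives $\|[L,\psi]\Pi f\|_{L^2}\lesssim\|\jb{\ell}^{-1}\Pi f\|_{L^2}$.

The $S^0$ seminorms of $\Pi$ that we use are $\lesssim\eta^{-C_1}$, where $C_1$ depends only on $N_0$. So $[T_g,\Pi]f$ is the sum of a low-high term $B[U,f]$ with $\|B\|\lesssim\eta^{-C_1}$ and a term of $L^2$ norm $\lesssim\eta^{-C_1}\uu^2\|f\|_{L^2}$. By Lemma \ref{LH}, \eqref{LE}, and Lemma \ref{CV},
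\[
\|[T_g,\Pi]f\|_{\mathcal T'}\lesssim\eps_1\eta^{-C_1}\mathcal K,\qquad\|h\|_{\mathcal T}+\|\Pi h\|_{\mathcal T}\lesssim\eta^{-C_0-C_1}\mathcal K .
\]
Integrating \eqref{morid},
\[
\|\jb{\ell}^{-1}\Pi f\|_{L^2L^2}^2\lesssim\eta^{-C_0-2C_1-1/2}\big(\|f\|_{L^\infty L^2}^2+\mathcal K\|Lf\|_{\mathcal T'}+\eps_1\mathcal K^2\big).
\]
We fix $C_0=2C_1+1$. Together with \eqref{enid} and \eqref{LE}, this gives
\[
\mathcal K^2\lesssim\|f(T)\|_{L^2}^2+\mathcal K\|Lf\|_{\mathcal T'}+\eps_1\mathcal K^2,
\]
which is the first claim.

For a free wave, \eqref{morid} with $g=0$ gives $\|\jb{\ell}^{-1}\Pi f\|_{L^2L^2}\lesssim\eta^{-1/4}\|f(T)\|_{L^2}$. The second claim follows by integration in $\tau$, since $\|T_gf\|_{L^2L^2}\lesssim\|\uu\|_{L^2}\|f\|_{L^\infty H^1}$.\qed

\section{Energy estimates, II: strongly semilinear terms}\label{S5}

Fix $\sigma_1,\sigma_2,\sigma_3\in\mathcal P$, and abbreviate $\Lambda_{\sigma_i},b_{\sigma_i},c_{\sigma_i}$ to $\Lambda_i,b_i,c_i$. On $\Gamma=\{\xi_1+\xi_2+\xi_3=0\}$, with coordinates $(\xi_2,\xi_3)$, let
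\begin{equation}\label{PhiUps}
\begin{gathered}
E_i=\Lambda_i(\xi_i),\qquad v_i=\nabla\Lambda_i(\xi_i),\qquad\Phi=E_1+E_2+E_3,\\
\Upsilon=\nabla^2_{\xi_2,\xi_3}\Phi\big[\nabla_{\xi_2}^\perp\Phi,\nabla_{\xi_3}^\perp\Phi\big]=\nabla^2\Lambda_1(\xi_1)\big[(v_2-v_1)^\perp,(v_3-v_1)^\perp\big].
\end{gathered}
\end{equation}
All derivatives of positive order of $\Phi$ and $\Upsilon$ are bounded.

\subsection{The main $L^2$ lemma}

The next lemma is a version of \cite[Lemma 5.1]{DIP}. Fix $\chi_0\in C_c^\infty((0,\infty))$ equal to $1$ on $[1,2]$.

\begin{lemma}\label{L2lem}
Let $M\ge2$ and $|\tau|\le6T^{-1/4}$. If $\|a\|_{C^4(\Gamma)}\le1$ and $a$ is supported where all $|\xi_i|\le M$, then
\[
\Big|\int_\Gamma T\widehat{\chi_0}\big(T(\Phi-\tau)\big)\,a\,f_2(\xi_2)f_3(\xi_3)\Big|\lesssim M^CT^{-c_\ast}\|f_2\|_{L^2}\|f_3\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Normalize $f_2,f_3$ in $L^2$. Let $\rho=T^{-\gamma}$, with $\gamma\in(0,1/10)$ small. In view of the trivial bound $CTM^2$, we may assume that $T$ is large and that $M$ is at most a small power of $1/\rho$. We may insert the cutoff $\varphi((\Phi-\tau)/\rho^2)$, since $\widehat{\chi_0}$ decays rapidly. Then $|\Phi|\le\rho$ on the support. We split further with $\varphi(\Upsilon/\rho)$.

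{\bf Case 1: $|\Upsilon|\ge\rho$.} Let $a_1$ be the resulting amplitude, and write $x=\xi_3$, $y=\xi_2$. We use the standard lifting for Radon transforms \cite[Chapter XI]{St}. For every $x_0\in[1,2]$, our operator is
\[
f_2\mapsto Tx_0\iint e^{-iT\Theta}\chi_0(x_0y_0)a_1(x,y)f_2(y)\,dy_0dy,\qquad\Theta:=x_0y_0(\Phi-\tau).
\]
In the variables $\mathbf x=(x_0,x)$ and $\mathbf y=(y_0,y)$,
\[
|\det\nabla^2_{\mathbf x,\mathbf y}\Theta|=(x_0y_0)^2\big|(\Phi-\tau)\det\nabla^2_{x,y}\Phi-\Upsilon\big|\gtrsim\rho .
\]
Localize $\mathbf x$ and $\mathbf y$ to balls whose radius is a small multiple of $\rho$. On each piece $|\nabla_{\mathbf y}(\Theta(\mathbf x,\mathbf y)-\Theta(\mathbf x',\mathbf y))|\gtrsim\rho|\mathbf x-\mathbf x'|$. Consider the oscillatory integral operator on $L^2(\R^3)$ with this phase and amplitude, and compose it with its adjoint. After four integrations by parts, the kernel is $\lesssim(M/\rho)^C\jb{T|\mathbf x-\mathbf x'|}^{-4}$. By Schur's test the operator has norm $\lesssim(M/\rho)^CT^{-3/2}$. This case thus contributes $\lesssim(M/\rho)^CT^{-1/2}$, which suffices if $\gamma$ is small.

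In the remaining cases $|\Upsilon|\le2\rho$, and we take absolute values. We dominate $T|\widehat{\chi_0}(T(\Phi-\tau))|$ by $\sum_\lambda T(T\lambda)^{-2}\mathbf 1_{|\Phi-\tau|\le\lambda}$, where $\lambda\in[1/T,4\rho^2]$ is dyadic. It suffices to bound the integral over each set $\{|\Phi-\tau|\le\lambda\}$ by $M^Cm\lambda\rho^{c_\ast}$.

{\bf Case 2: $|\xi_2\times\xi_3|\ge\rho^{1/16}$.} For fixed $|\xi_2|$ and $|\xi_3|$, the phase is monotone in the relative angle on each half circle. Its derivative has size $c_1^2|\xi_2\times\xi_3|/|E_1|$. So the angle lies in a set of measure $\lesssim M\lambda\rho^{-1/16}$. We apply Young's inequality on the circle and the Cauchy--Schwarz inequality in the radii. By Proposition \ref{phase} (ii), the integral is $\lesssim M^C\lambda\rho^{1/8-1/16}$.

{\bf Case 3: $|\xi_2\times\xi_3|\le\rho^{1/16}$.} By Proposition \ref{phase} (iii), $\xi_1$ lies in a radial set of measure $\lesssim M^C\rho^{c_\ast}$. We apply Lemma \ref{LW} with $f_1$ the indicator function of this set.
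\end{proof}

\subsection{Proof of Lemma \ref{SS}}

We first prove two bilinear estimates that lose derivatives.

\begin{lemma}\label{bil}
Assume that $\phi$ and $f$ have frequencies $|\xi|\le M$, where $M\ge2$, and that $\|B\|_{C^{N_0}}\le1$ on the region $|\xi|,|\zeta|\le2M$.

{\rm(i)} We have $\|B[\phi,f]\|_{X'_\sigma}\lesssim M^Cm^2[\phi]_{X_\mu}\|f\|_{X_\nu}$.

{\rm(ii)} If $\phi=e^{-it\Lambda_\mu}\phi_0$, then $\|B[\phi,f]\|_{X'_\sigma}\lesssim M^CT^{-c_\ast}\|\jb{x}^4\phi_0\|_{L^1}\|f\|_{X_\nu}$.
\end{lemma}

\begin{proof}
The localized symbol has an integrable kernel, so H\"older's inequality holds for $B$ with a loss of $M^C$. The $L^2L^2$ bounds follow from Lemma \ref{lin} (i) and \eqref{disp}. It remains to estimate $\int_\R\mathbf 1_J\jb{B[\phi,f],h}\,dt$, where $\|h\|_{X_\sigma}\le1$ and $h$ has frequencies $|\xi|\le4M$. We take $(\sigma_1,\sigma_2,\sigma_3)=(\mu,\nu,-\sigma)$.

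Given $\kappa'\le1$, split $\mathbf 1_J$ and each profile into low and high parts with the time-frequency cutoff $\varphi(\tau/\kappa')$. Both parts are bounded in $L^\infty$ and in $X$ respectively, and
\[
\|f^{hi}\|_{L^2(\R\times\R^2)}\lesssim\|f\|_X/\kappa',\qquad\|\mathbf 1_J^{hi}\|_{L^1}\lesssim1/\kappa',\qquad|\widehat{\mathbf 1_J}(\tau)|\lesssim\min(T,|\tau|^{-1}).
\]

For (i), take $\kappa'=\kappa/10$, with $\kappa=\kappa(4M)$ as in Proposition \ref{phase}. Terms with a high profile are bounded by an $L^2\times L^4\times L^4$ estimate. Terms with $\mathbf 1_J^{hi}$ are bounded by Bernstein's inequality. The remaining term is a superposition of integrals over $\Gamma$, with kernels $\lesssim\min(T,|\Phi-\tau|^{-1})\mathbf 1_{|\Phi-\tau|\le2\kappa'}$ and $|\tau|\le6\kappa'$. We decompose dyadically in $|\Phi-\tau|$ into $O(m)$ pieces and apply Lemma \ref{LW}.

For (ii), insert $\chi_0(t/T)$, leave $\phi$ undecomposed, and take $\kappa'=T^{-1/4}$. By \eqref{disp}, the terms with a high part gain at least $T^{-1/2}/\kappa'=T^{-1/4}$. The remaining term is a superposition of the integrals in Lemma \ref{L2lem}, with $a$ a localized multiple of $B\widehat{\phi_0}$. The factor $\mathbf 1_J^{lo}$ costs $O(m)$.
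\end{proof}

To prove Lemma \ref{SS}, note that in $B[P_KU_\mu,f]$ we may restrict $f$ to frequencies $\lesssim K^4$. Lemma \ref{bil} bounds the left-hand side by
\[
\sum_KK^C\big(m^2[P_KU^\rem]_X+T^{-c_\ast}\|\jb{x}^4P_KV^\loc\|_{L^1}\big)\|B\|\,\|\jb{D}^{-2}f\|_X .
\]
The second term is present only for $K\lesssim R$. The lemma follows from \eqref{loc} and \eqref{rem}.\qed

\section{Dispersive control and the proof of Proposition \ref{boot}}\label{S6}

\subsection{The energy and weighted norms}

\begin{lemma}\label{eqs}
The functions $W^0$ and $W^1$ solve linearized equations with $F=0$. The function $\jb{x}^\theta U$ solves one with $\|F(t)\|_{L^2}\lesssim\|U(t)\|_{L^2}$.
\end{lemma}

\begin{proof}
For the block $\jb{D}^kU$, with $k\in\{N,N+1\}$, the right-hand side of \eqref{Lin} is
\[
-i\sum_l[\jb{D}^k,G_l(Y)]A_l(D)U+\jb{D}^kQ(Y).
\]
The terms of degree at least three are cubic, by the Kato--Ponce \cite{KP} and Moser inequalities. The quadratic terms have symbols of the form
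\[
(\jb{\xi+\zeta}^k-\jb{\zeta}^k)p(\xi)p_1(\zeta)\qquad\text{or}\qquad\jb{\xi+\zeta}^kp(\xi)p'(\zeta),
\]
with $p,p'\in S^0$ and $p_1\in S^1$. Split them with $\varphi(\jb{\xi}/\jb{\zeta})$, exchange the two arguments in the piece where $\jb{\xi}\ge\jb{\zeta}$, and divide by $\jb{\zeta}^k$. The resulting symbols are admissible.

Next, $\Omega$ commutes with $\Lambda$, and $[\Omega,p(D)]$ is a multiplier of the same order as $p$. So the right-hand side for $\Omega U$ is a sum of terms $H\,p(D)W^0$. Here $p\in S^0$, and $H$ is a smooth function of $(Y,A_l(D)U)$ vanishing at the origin. For $\jb{D}\Omega U$ we obtain instead the terms $\jb{D}H\jb{D}^{-1}p(D)W^1$ and $-i[\jb{D},G_l(Y)]A_l(D)\Omega U$. The linear parts of $H$ and $G_l$ give admissible symbols, and the rest is cubic.

Finally, write $Q(Y)=\widetilde Q(Y)Y$ with $\widetilde Q(0)=0$, and multiply \eqref{sys} by $\jb{x}^\theta$. The commutators of $\jb{x}^\theta$ with $\Lambda$, $A_l(D)$, and $q(D)$ are bounded on $L^2$ by Lemma \ref{CV} (ii). They form the source.
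\end{proof}

All three functions have $L^2$ norm $\lesssim\eps_0$ on $[0,2]$. Iterating \eqref{E1} over the dyadic intervals gives $\|W^1(t)\|_{L^2}\lesssim\eps_0\jb{t}^{\delta/4}$. Iterating \eqref{E3} then gives $\|W^0(t)\|_{L^2}\lesssim\eps_0$. By \eqref{E2}, $\|\jb{D}^{-2}W^0\|_X\lesssim m\eps_0$. Finally, \eqref{E1} gives
\[
\|\jb{x}^\theta U\|_{L^\infty L^2}\le\tfrac32\|\jb{x}^\theta U(T)\|_{L^2}+C\eps_0T,
\]
so $\|\jb{x}^\theta U(t)\|_{L^2}\lesssim\eps_0\jb{t}$. This improves \eqref{B1} and the first term of \eqref{B2}.

\subsection{The increments of the profile}

By Lemma \ref{lin} (ii), and since $\eps_1^2\le\eps_0$, it remains to prove that
\begin{equation}\label{last}
\|(\partial_t+i\Lambda)U\|_{X'}\lesssim\eps_1^2m^{-102}.
\end{equation}
By \eqref{inf}, the terms of degree at least three in \eqref{sys} are $\lesssim\eps_1^3m^{-140}$ in $(L^1\cap L^2)L^2$.

The symbols of the quadratic terms and their derivatives grow at most linearly. Decompose both factors as in Lemma \ref{dec}, and then into dyadic frequencies $K_1,K_2$. If both factors are remainders, Lemma \ref{bil} (i) and \eqref{rem} give the bound
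\[
\eps_1^2m^{2-40-80}\sum_{K_1,K_2}(K_1K_2)^{C-N/30}\lesssim\eps_1^2m^{-118}.
\]
Otherwise we may assume, by symmetry, that the first factor comes from $U^\loc$. Lemma \ref{bil} (ii), \eqref{loc}, and \eqref{rem} then give the bound $\eps_1^2R^CT^{-c_\ast}$. This proves \eqref{last} and Proposition \ref{boot}.\qed

\section{Estimates on phase functions}\label{S7}

We use the notation \eqref{PhiUps}. For $M\ge2$, let $\Gamma_M$ be the part of $\Gamma$ where all $|\xi_i|\le M$. We need the \L ojasiewicz inequality in the following form \cite[Theorem 2.6.6 and Proposition 2.6.2]{BCR}. If $H_1,H_2$ are continuous semialgebraic functions on $\R^n$, and $H_1$ vanishes wherever $H_2$ does, then for some $C$
\begin{equation}\label{Loj}
|H_1(x)|^C\le C'\jb{x}^{C'}|H_2(x)| .
\end{equation}

\subsection{Resonant sets}

\begin{proposition}\label{phase}
Assume {\rm(NR)}, and let $0<\rho\le1$.

{\rm(i)} There is $\kappa=\kappa(M)=M^{-C}$ with the following property. At each point of $\Gamma_M$ where $|\Phi|\le\kappa$, some permutation $(i,j,k)$ of $(1,2,3)$ satisfies $|\xi_i|\ge\kappa$ and $|v_j-v_k|\ge\kappa$.

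{\rm(ii)} On $\Gamma_M\cap\{|\Phi|+|\Upsilon|\le\rho\}$, the pair $(r_2,r_3)=(|\xi_2|,|\xi_3|)$ lies in a set of measure $\lesssim M^C\rho^{1/4}$ with respect to $r_2r_3\,dr_2dr_3$.

{\rm(iii)} On $\Gamma_M\cap\{|\Phi|+|\Upsilon|+|\xi_2\times\xi_3|\le\rho\}$, the distance from $|\xi_1|$ to a fixed finite set is $\lesssim M^C\rho^{c_\ast}$.
\end{proposition}

\begin{proof}
{\bf Proof of (i).} The function $|\Phi|+\sum|\xi_i||v_j-v_k|$, with the sum over permutations, has no zeros. Indeed, at a zero at least two of the three differences of velocities would be nonzero, by (NR). Then two of the $\xi_i$, hence all three, would vanish, and all velocities would be equal. The claim follows from \eqref{Loj} with $H_1=1$.

{\bf Proof of (ii).} As in \cite[Section 8]{DIP}, we express $\Upsilon$ through the energies. Since $\nabla^2\Lambda_1=(c_1^2\,\mathrm{Id}-v_1\otimes v_1)/E_1$,
\begin{equation}\label{Ups}
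\begin{split}
E_1\Upsilon&=c_1^2(v_2-v_1)\cdot(v_3-v_1)-(v_1\times v_2)(v_1\times v_3)\\
&=(c_1^2-v_1\cdot v_2)(c_1^2-v_1\cdot v_3)-(c_1^2-|v_1|^2)(c_1^2-v_2\cdot v_3).
\end{split}
\end{equation}
Substituting $v_i=c_i^2\xi_i/E_i$, we find that $c_1^{-4}E_1^3E_2E_3\Upsilon$ equals
\[
P:=(E_1E_2-c_2^2\,\xi_1\cdot\xi_2)(E_1E_3-c_3^2\,\xi_1\cdot\xi_3)-b_1^2\big(E_2E_3-c_1^{-2}c_2^2c_3^2\,\xi_2\cdot\xi_3\big).
\]
We have $2\xi_i\cdot\xi_j=|\xi_k|^2-|\xi_i|^2-|\xi_j|^2$ and $|\xi_i|^2=(E_i^2-b_i^2)/c_i^2$. So $P$ is a polynomial of degree at most $4$ in $(E_1,E_2,E_3)$. Let $P_0(E_2,E_3)$ be its restriction to the plane $E_1+E_2+E_3=0$.

We claim that $P_0\not\equiv0$. On this plane the quadratic part of the first factor of $P$ is
\[
\tfrac12c_2^2\big[(c_1^{-2}-c_2^{-2})E_1^2+(c_2^{-2}-c_3^{-2})E_3^2\big].
\]
The same formula, with the indices $2$ and $3$ exchanged, holds for the second factor. Hence $P_0$ has degree $4$ unless $c_1=c_2=c_3$. In that case $P_0$ is constant, and
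\[
4P_0=(b_1+b_2+b_3)(b_1+b_2-b_3)(b_1-b_2+b_3)(-b_1+b_2+b_3),
\]
which is nonzero by (NR).

On the set in (ii) we have $|P_0(E_2,E_3)|\lesssim M^C\rho$. Some directional derivative of $P_0$, of order at most $4$, is a nonzero constant. So this inequality confines $(E_2,E_3)$ to a set of measure $\lesssim M^C\rho^{1/4}$. The claim follows because $r_i\,dr_i=c_i^{-2}E_i\,dE_i$.

{\bf Proof of (iii).} By \eqref{Loj}, it suffices to show that $|\xi_1|$ takes finitely many values where $\Phi=\Upsilon=\xi_2\times\xi_3=0$. After a rotation, $\xi_i=(x_i,0)$. Then \eqref{Ups} gives $v_1=v_2$ or $v_1=v_3$, and by symmetry we consider the first case.

If the semialgebraic set $\{(x_2,x_3):\Phi=0,\ v_1=v_2\}$ were infinite, it would contain a smooth arc. Along the arc $0=d\Phi=(v_3-v_1)\,dx_3$, so $x_3$ is constant by (NR). By analyticity,
\[
\Lambda_1(x_2+x_3,0)+\Lambda_2(x_2,0)=-\Lambda_3(x_3,0)\qquad\text{for all }x_2\in\R .
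\]
If the left-hand side is bounded, its limits as $x_2\to\pm\infty$ are opposite to each other. This forces $\Lambda_3(x_3,0)=0$, which is impossible.
\end{proof}

\subsection{Bounds on sublevel sets}

\begin{lemma}\label{LW}
Let $\lambda>0$ and $|\tau|+\lambda\le\kappa(M)$. Then
\[
\int_{\Gamma_M}\mathbf 1_{|\Phi-\tau|\le\lambda}\,|f_1(\xi_1)f_2(\xi_2)f_3(\xi_3)|\lesssim M^C\lambda\log(2/\lambda)\,[f_1]\,\|f_2\|_{L^2}\|f_3\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $F_1(r)=\sup_{|\xi|=r}|f_1(\xi)|$. Sobolev's inequality on circles gives $\|F_1\|_{L^2(rdr)}\lesssim[f_1]$. Let $F_2,F_3$ be the quadratic means of $f_2,f_3$ over circles. The phase is invariant under simultaneous rotations. Averaging over them and using the Cauchy--Schwarz inequality, we may replace each $|f_i|$ by $F_i(|\xi_i|)$. We normalize $\|F_i\|_{L^2(rdr)}=1$.

The problem is now symmetric in the three indices. By Proposition \ref{phase} (i), we may restrict to $|\xi_1|\ge\kappa$ and $|v_2-v_3|\ge\kappa$. Write $\xi_1=(r,0)$ and $\xi_2=(x,y)$. We have to bound
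\[
\iiint_{\mathcal O}F_1(r)F_2(|\xi_2|)F_3(|\xi_3|)\,r\,dxdydr,
\]
where $\mathcal O$ is the region in $\Gamma_M$ defined by $r\ge\kappa$, $|\nabla_{x,y}\Phi|\ge\kappa$, and $|\Phi-\tau|\le\lambda$.

Suppose first that $|y|\le\lambda^2$. One of $|\xi_2|,|\xi_3|$ is at least $\kappa/2$. On that part of the strip, the corresponding radial function has $L^2(dxdy)$ norm $\lesssim\lambda\kappa^{-1/2}$. So this region contributes $\lesssim M\lambda\kappa^{-1/2}$.

The rest is at most $(\mathcal I_1\mathcal I_2)^{1/2}$, where
\[
\mathcal I_1=\iiint_{\mathcal O,\,|y|\ge\lambda^2}\frac{F_1(r)^2}{|y|}\,r\,dxdydr,\qquad\mathcal I_2=\iiint_{\mathcal O}F_2^2F_3^2\,r|y|\,dxdydr .
\]
The phase is even in $y$ and has bounded second derivatives, so $|\partial_y\Phi|\lesssim|y|$. On $\mathcal O$ we therefore have either $|\partial_x\Phi|\ge\kappa/2$, or $|\partial_y\Phi|\ge\kappa/2$ and $|y|\gtrsim\kappa$. Fix $r$. In the first case, for each $y$ the admissible $x$ have measure $\lesssim M\kappa^{-2}\lambda$, as one sees by dividing into intervals of length a small multiple of $\kappa$. In the second case the same holds with $x$ and $y$ exchanged. Hence $\mathcal I_1\lesssim M^C\lambda\log(2/\lambda)$.

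In $\mathcal I_2$ we change variables to $r_2=|\xi_2|$ and $r_3=|\xi_3|$. This map is two-to-one, and $r|y|\,dxdy=r_2r_3\,dr_2dr_3$. For fixed $r_2$ and $r_3$, the phase is monotone in $r$, with derivative of size $\gtrsim\kappa$ when $r\ge\kappa$. Hence $\mathcal I_2\lesssim\lambda/\kappa$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).

\bibitem{BHT} I. Bejenaru, S. Herr, and D. Tataru, A convolution estimate for two-dimensional hypersurfaces, Rev. Mat. Iberoam. 26 (2010).

\bibitem{BCW} J. Bennett, A. Carbery, and J. Wright, A non-linear generalisation of the Loomis--Whitney inequality and applications, Math. Res. Lett. 12 (2005).

\bibitem{BG} F. Bernicot and P. Germain, Bilinear dispersive estimates via space time resonances, dimensions two and three, Arch. Ration. Mech. Anal. 214 (2014).

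\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, Real Algebraic Geometry, Springer, 1998.

\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, II, Geom. Funct. Anal. 3 (1993).

\bibitem{CV} A. P. Calder\'on and R. Vaillancourt, A class of bounded pseudo-differential operators, Proc. Nat. Acad. Sci. USA 69 (1972).

\bibitem{DFX} J.-M. Delort, D. Fang, and R. Xue, Global existence of small solutions for quadratic quasilinear Klein--Gordon systems in two space dimensions, J. Funct. Anal. 211 (2004).

\bibitem{De} Y. Deng, Multispeed Klein--Gordon systems in dimension three, Int. Math. Res. Not. (2018).

\bibitem{DIP} Y. Deng, A. D. Ionescu, and B. Pausader, The Euler--Maxwell system for electrons: global solutions in 2D, Arch. Ration. Mech. Anal. 225 (2017).

\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader, and F. Pusateri, Global solutions of the gravity-capillary water-wave system in three dimensions, Acta Math. 219 (2017).

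\bibitem{Doi} S. Doi, On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions, J. Math. Kyoto Univ. 34 (1994).

\bibitem{Ge} P. Germain, Global existence for coupled Klein--Gordon equations with different speeds, Ann. Inst. Fourier 61 (2011).

\bibitem{IP} A. D. Ionescu and B. Pausader, Global solutions of quasilinear systems of Klein--Gordon equations in 3D, J. Eur. Math. Soc. 16 (2014).

\bibitem{KP} T. Kato and G. Ponce, Commutator estimates and the Euler and Navier--Stokes equations, Comm. Pure Appl. Math. 41 (1988).

\bibitem{Kl} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Me} G. M\'etivier, Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems, Edizioni della Normale, 2008.

\bibitem{OTT} T. Ozawa, K. Tsutaya, and Y. Tsutsumi, Global existence and asymptotic behavior of solutions for the Klein--Gordon equations with quadratic nonlinearity in two space dimensions, Math. Z. 222 (1996).

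\bibitem{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985).

\bibitem{ST} J. C. H. Simon and E. Taflin, The Cauchy problem for non-linear Klein--Gordon equations, Comm. Math. Phys. 152 (1993).

\bibitem{St} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.

\bibitem{Su1} H. Sunagawa, On global small amplitude solutions to systems of cubic nonlinear Klein--Gordon equations with different mass terms in one space dimension, J. Differential Equations 192 (2003).

\bibitem{Su2} H. Sunagawa, A note on the large time asymptotics for a system of Klein--Gordon equations, Hokkaido Math. J. 33 (2004).

\bibitem{Ts} Y. Tsutsumi, Stability of constant equilibrium for the Maxwell--Higgs equations, Funkcial. Ekvac. 46 (2003).

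\bibitem{Zh} X. Zhu, Global solutions of multispeed semilinear Klein--Gordon systems in space dimension two, preprint.

\end{thebibliography}

\end{document}
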